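# The mean-field limit for singular Cucker–Smale and Newtonian particles in three dimensions: the full sub-Coulomb range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove propagation of chaos for deterministic second-order particle systems in $\mathbb R^3$ with interactions of size $|x|^{-\alpha}$, for every $\alpha<2$, on a time interval independent of the number of particles. There is no cutoff and no noise. The theorem covers the singular Cucker–Smale model, including its collision-avoiding regime, and attractive or repulsive Riesz forces. The trajectories converge at the rate $N^{-1/2+\varepsilon}$.

## 1. The problem and the result

Consider particles $Z_i=(X_i,V_i)\in\mathbb R^3\times\mathbb R^3$ solving
$$\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K(Z_i-Z_j),\qquad 1\le i\le N.\tag{1}$$
We assume that $K(x,v)$ is $C^2$ on $\{x\neq0\}$ and that, on bounded sets,
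$$|\partial_x^a\partial_v^bK(x,v)|\le C|x|^{-\alpha-|a|},\qquad |a|+|b|\le2.$$
The main examples are the Cucker–Smale kernel $K=-|x|^{-\alpha}v$ and the forces $K=\pm x|x|^{-\alpha-1}$. The Coulomb force has $\alpha=2$. The expected limit is
$$\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot(Ef)=0,\qquad E_t=K*f_t.\tag{2}$$

**Previous results.** Choi and Zhang [1] treated the singular Cucker–Smale model in dimension one for $\alpha<1$. They used a first-order reduction and left higher dimensions open. Mucha and Peszek [2] constructed measure solutions as limits of particle systems for $\alpha<1/2$. Peszek and Poyato [3] extended the first-order reduction to a different, matrix-valued model. In three dimensions, Carrillo, Choi and Hauray [4] proved local well-posedness of the kinetic Cucker–Smale equation for $\alpha<2$.

For Newtonian systems in $\mathbb R^3$ without cutoff or noise, the mean-field limit was known in the following ranges.

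| Authors | Range |
|---|---|
| Hauray–Jabin [5] | $\alpha<1$ |
| Grass [6] | $\alpha\le4/3$ |
| Bresch–Duerinckx–Jabin [7] | $\alpha<3/2$ |
| Duerinckx–Jabin [8] | $\alpha<\frac32+\frac{19-\sqrt{265}}{16}\approx1.67$ |

Duerinckx and Jabin note that their method also extends to Cucker–Smale interactions. Nam and Nguyen [9] reach all $\alpha<2$ for Newtonian forces after adding a vanishing Brownian noise. They call the removal of this noise in three dimensions an important open question.

**Theorem.** *Let $0<\alpha<2$ and $s=\min(2-\alpha,\frac12)$. Let $f_0$ be a compactly supported probability density with $\sqrt{f_0}$ Lipschitz; any $C_c^2$ density qualifies. Let $f$ be a bounded, compactly supported solution of (2) on $[0,T_*]$ with datum $f_0$. Take $Z_1(0),\dots,Z_N(0)$ independent with law $f_0$, and let $\bar Z_i$ be the characteristic of (2) starting at $Z_i(0)$.*

*There is $T\in(0,T_*]$, depending only on $K$, $\alpha$ and $f$, with the following property. For every $0<\varepsilon\le s/2000$ and all large $N$, with probability at least $1-N^{-\varepsilon/2}$, system (1) has a collision-free classical solution on $[0,T]$, and*
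$$\frac1N\sum_i\sup_{[0,T]}|Z_i-\bar Z_i|^2\le N^{-1+5\varepsilon},\qquad \max_i\sup_{[0,T]}|Z_i-\bar Z_i|\le N^{-s/6}.$$

In particular, any fixed number of trajectories converge in law to independent characteristics, and the empirical measure converges to $f_t$.

For short times, this answers the question of [9] for Riesz forces, with a rate. It also derives the kinetic Cucker–Smale equation in the whole range of exponents of [4]. The theorem does not reach $\alpha=2$. Unlike [7–9], it needs bounds on derivatives of $K$, and $T$ may be shorter than the lifespan of $f$.

**Method.** A close encounter greatly amplifies perturbations of the initial data. We therefore parametrize solutions by relative positions at the close encounters themselves. In these coordinates the system is stable. We can then replace a few tagged particles by prescribed curves while preserving all close encounters among the others. This changes probabilities by a bounded factor (Proposition 7), and so controls the statistics of encounters.

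Collision parameters as coordinates are familiar from Lanford's work [10]. The comparison with independent characteristics follows [6, 11]. The random rounding in Section 5 is the Laplace mechanism of differential privacy [12].

## 2. Charts

Increasing $\alpha$ if necessary, assume $\alpha=2-s$. Let $\operatorname{supp}f_t\subset B_M\subset\mathbb R^6$. Since $\alpha+1<3$, the field $E$ is bounded and Lipschitz on $B_{M+1}$. Put
$$\ell=N^{-1/2},\quad R=N^{2\varepsilon}\ell,\quad \lambda=N^{s/100},\quad \Lambda=N^\varepsilon\lambda,\quad L=\lceil200/s\rceil .$$
Constants $C,c$ depend only on $K,\alpha,f$. We fix $T\le\min(T_*,\frac12)$ so that the finitely many expressions $CT$ below are small enough. Then $N$ is taken large in terms of all other parameters.

Write $X_{ij}=X_i-X_j$, and similarly for other curves. On bounded sets,
$$|K(z)-K(z')|\le C\big(|x|^{-\alpha-1}+|x'|^{-\alpha-1}\big)|x-x'|+C|x|^{-\alpha}|v-v'|.\tag{3}$$

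A **chart** on a set $I$ of labels is a forest on $I$ whose trees are rooted and have at most $2L$ vertices. Each edge $e$ is oriented and carries two times $t_e,t'_e$. The **coordinates** of a family of curves $Z_i=(X_i,\dot X_i)$ are the initial states $Z_r(0)$ of the roots and, for each edge,
$$Y_e=X_e(t_e),\qquad U_e=\frac{X_e(t'_e)-Y_e}{t'_e-t_e}.$$

Let $P_{ij}$ denote the tree path from $i$ to $j$. In each tree, at most one edge $e$ may be **special**. It then comes with a path $P_{ij}\ni e$, consistently oriented, such that $|t'_e-t_g|\le|t'_e-t_e|$ for all $g\in P_{ij}$. Its coordinate $U_e$ is defined instead by
$$X_{ij}(t'_e)=\sum_{g\in P_{ij}}Y_g+(t'_e-t_e)U_e.\tag{4}$$
For either kind of edge, set $U_e=\dot X_e(t_e)$ if $t'_e=t_e$. A chart is **simple** if it has no special edges and $t_e'=t_e$ throughout.

Set $\sigma_{ij}(t)=\max_{e\in P_{ij}}|t-t_e|$ if $i,j$ lie in one tree, and $\sigma_{ij}=1$ otherwise. For position curves $\xi$ on an interval $[0,\tau]$ containing the chart times, let $\|\xi\|_i$ be the maximum of $\sup(|\xi_k|+|\dot\xi_k|)$ over all $k$ in the tree of $i$.

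**Lemma 1.** *For straight-line motions, the map from initial data to coordinates has determinant $\pm1$. If all coordinates of $\xi$ have size at most $a$, then*
$$\|\xi\|_i\le Ca+C\sum_{k\in\text{tree of }i}\operatorname{osc}\dot\xi_k,\qquad |\xi_{ij}(t)|\le Ca+C\sigma_{ij}(t)(\|\xi\|_i+\|\xi\|_j).$$

*Proof.* For an ordinary edge, $U_e$ is a time average of $\dot\xi_e$. For a special edge, it is such an average plus averages of $\dot\xi_g$ over ordinary edges $g$, with coefficients in $[-1,1]$. So on straight lines the map is triangular, with unit diagonal, in the root and edge variables.

The same observation bounds the velocities of the root and the ordinary edges, and then that of the special edge. The positions follow from the root position and the $Y_e$. The last inequality follows from $\xi_{ij}(t)=\sum_{e\in P_{ij}}\pm\big(Y_e+\int_{t_e}^t\dot\xi_e\big)$. ∎

Next consider linear systems
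$$\ddot\xi_i=\sum_{j\in I\cup\{0\}}\big(A_{ij}(t)\xi_{ij}+B_{ij}(t)\dot\xi_{ij}\big),\qquad i\in I,$$
where $\xi_0=0$ and $\sigma_{i0}=1$. Put $[A,B]_{ij}=\int_0^\tau(|A_{ij}|\sigma_{ij}+|B_{ij}|)\,dt$. Call the system **small** if
$$\sum_j[A,B]_{ij}+\sum_j[A,B]_{ji}\le c_0\quad\text{for every }i\in I.$$
Let $D(A,B)$ be the absolute determinant of the map from initial data to the coordinates of the solution.

**Lemma 2.** *For a suitable $c_0=c_0(L)>0$, small systems have $D\ne0$, and any two of them satisfy*
$$|\log D(A,B)-\log D(A',B')|\le C\sum_{i,j}[A-A',B-B']_{ij}.$$

*Proof.* Let $\xi$ have zero coordinates and solve the system, except for velocity jumps $h_i$ at one time $t$. Summing Lemma 1 over $i$ gives
$$\sum_i\|\xi\|_i\le Cc_0\sum_i\|\xi\|_i+C\sum_i|h_i|.$$
Hence $\sum\|\xi\|_i\le C\sum|h_i|$. Taking $h=0$ shows that $D\ne0$.

Write the system in first-order form, with matrix $\mathcal A$ and fundamental matrix $\Phi$. Let $y[\cdot]$ be the coordinate map and $\mathcal M=y[\Phi]$. The solution with zero coordinates and jump $h$ at time $t$ is
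$$\mathcal G_th=\mathbf 1_{>t}\Phi\,\Phi(t)^{-1}h-\Phi\,\mathcal M^{-1}y\big[\mathbf 1_{>t}\Phi\,\Phi(t)^{-1}h\big].$$
Duhamel's formula and cyclicity of the trace give
$$\delta\log D=\operatorname{tr}(\mathcal M^{-1}\delta\mathcal M)=-\int_0^\tau\operatorname{tr}\big(\delta\mathcal A(t)\,\mathcal G_t(t^-)\big)\,dt.$$
Only the velocity rows of $\delta\mathcal A$ are nonzero. A diagonal entry belonging to particle $i$ is a component of $\sum_j(\delta A_{ij}\xi_{ij}+\delta B_{ij}\dot\xi_{ij})(t^-)$, where $\xi$ is the response to a unit jump. By the first paragraph and Lemma 1, this entry is at most $C\sum_j(|\delta A_{ij}|\sigma_{ij}+|\delta B_{ij}|)$. Small systems form a convex set, so we may integrate along a segment. ∎

## 3. Reference curves and typical data

A **model** on $[0,\tau]$, $\tau\le T$, consists of a chart with one tree and curves $Z_i=(X_i,\dot X_i)$ in $B_{M+1}$ such that
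$$|X_{ij}|\ge N^{-2},\qquad \frac1N\int_0^\tau\big(|X_{ij}|^{-3}\sigma_{ij}+|X_{ij}|^{-2}\big)dt\le2\Lambda,\tag{5}$$
$$\Big|V_i(t)-V_i(0)-\int_0^t\Big(E(Z_i)+\frac1N\sum_{j\in\text{tree},\,j\ne i}K(Z_{ij})\Big)\Big|\le2R.$$
For any chart and curves, define
$$b_{ij}=\frac1N\int_0^\tau\big(|X_{ij}|^{-\alpha-1}\sigma_{ij}+|X_{ij}|^{-\alpha}\big)dt,$$
and let $b^-_{ij}$ be the contribution of the times when $|X_{ij}|\le N^{-1/4}$. Splitting at this distance shows that (5) implies
$$b_{ij}\le CN^{-s/4}\Lambda.\tag{6}$$

**Lemma 3.** *(a) Two models with the same interval and chart, whose coordinates differ by at most $N^{-10}$, are uniformly within $CR$ in phase space.*

*(b) There is a deterministic set $\Gamma$ of at most $N^C$ continuous curves $\gamma:[0,T]\to B_{M+1}$, with $C$-Lipschitz positions $\gamma^x$, such that every curve of every model is uniformly within $CR$ of some $\gamma\in\Gamma$.*

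*Proof.* (a) By (3), (6) and Lemma 1, the difference $\xi$ satisfies
$$\operatorname{osc}\dot\xi_i\le(CT+o(1))\|\xi\|_i+CN^{-5}+8R.$$
Apply Lemma 1 again and absorb the first term.

(b) Round $\tau$ and the $t_e$ down to $N^{-10}\mathbb Z$, and use the resulting simple chart. The integral in (5) grows by at most $1$, which does not affect (a). On the discarded time interval the curves vary by at most $CR$.

There are at most $N^C$ choices of tree, rounded times, and coordinate cell of diameter $N^{-10}$. For each choice that occurs, select one rounded model and extend its curves as constants. ∎

Let $K_r=K\chi(x/r)$, where $\chi$ is smooth, vanishes for $|x|\le\frac12$ and equals $1$ for $|x|\ge1$. Let $\Pi$ be the projection onto the ball of radius $\ell_1=N^{-s/10}\ell$. For $\gamma\in\Gamma$ put $r_j=|\gamma^x-\bar X_j|$ and
$$\bar w_j(\gamma)=\frac1N\int_0^T(r_j+\ell)^{-3}dt,\qquad \bar k_j(\gamma,t)=\Pi\Big(\frac1N\int_0^tK_\ell(\gamma-\bar Z_j)\Big).$$
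An initial configuration is **typical** if the following hold for all $\gamma\in\Gamma$ and $t\le T$.

- **(T1)** All $f_0(Z_j(0))\ge N^{-1-\varepsilon}$ and all $|X_{ij}(0)|\ge N^{-1}$. The graph $\{|X_{ij}(0)|^3<\ell/(N\lambda)\}$ has components of size at most $L$.
- **(T2)** $\sum_j\min(\bar w_j,1)\le N^\varepsilon$ and $\frac1N\sum_j\int_0^T(r_j+N^{-1/4})^{-\alpha-1}dt\le CT$.
- **(T3)** $\big|\sum_j\bar k_j(\gamma,t)-\int_0^tE(\gamma)\big|\le N^\varepsilon\ell$.

We will use three elementary integrals. Put $\langle x\rangle=|x|+N^{-2}$. Uniformly in $Y\in\mathbb R^3$ and $|h|\le1$, with integration over $|U|\le C$,
$$\int\frac{dU}{\langle U\rangle^3}\le C\log N,\qquad \int\frac{dU}{\langle Y+hU\rangle}\le\frac C{\langle h\rangle},\qquad \int\frac{h^2\,dU}{\langle Y+hU\rangle^3}\le\frac{C\log N}{\langle h\rangle}.\tag{7}$$

**Lemma 4.** *The initial configuration is typical with probability at least $1-CN^{-\varepsilon}$.*

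*Proof.* By union bounds, (T1) fails with probability at most $C(N^{-\varepsilon}+N^{-1}+N\lambda^{-L})$.

The two sums in (T2) have independent terms, bounded by $1$ and $TN^{-1/4}$ respectively. Their means are at most $C\log N$ and $CT$. Chernoff's bound gives a failure probability smaller than any power of $N$, so we may sum over $\Gamma$.

For (T3), put $\bar m_j=\bar w_j\int_0^T(r_j+\ell)^{-1}dt$. The map
$$Z_j(0)\mapsto\Big(\bar X_j(t),\frac{\bar X_j(t')-\bar X_j(t)}{t'-t}\Big)$$
differs from the identity by a $CT$-Lipschitz map. Its law therefore has bounded density, and (7) gives $\mathbb E\bar m_j\le CN^{-1}\log^2N$.

Let $k_j=\frac1N\int_0^T|K_\ell(\gamma-\bar Z_j)|$. Cauchy–Schwarz, and a splitting at $r_j=N^{-1/5}$, give
$$k_j\le C\sqrt{\bar m_j/N},\qquad k_j\le CN^{-s/5}\sqrt{\bar m_j/N}+CN^{-3/5}.$$
Since $N^{-3/5}=o(\ell_1)$, the projection $\Pi$ changes the mean of the sum by at most $CN^{-2s/5}\mathbb E\bar m_j/\ell_1=o(\ell)$. Also $|K_\ell*f-E|\le C\ell$.

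The terms $\bar k_j$ are independent, bounded by $\ell$, and have total variance at most $C\ell^2\log^2N$. By Bernstein's inequality, a deviation of $N^\varepsilon\ell/2$ from the mean has probability at most $Ce^{-cN^\varepsilon}$. Sum over $\Gamma$ and a time grid of mesh $N^{-2}$. ∎

## 4. Good trajectories

Consider collision-free curves on $[0,\tau]$; we call $\tau$ the **horizon**. For each pair $e$ define a measure on $[0,\tau]$ and two weights:
$$\mu_e=\frac{dt+\ell\,\delta_0}{N|X_e(t)|^3},\qquad w_e=\mu_e([0,\tau]),\qquad m_e=w_e\Big(1+\int_0^\tau|X_e|^{-1}dt\Big).$$
Here $\delta_0$ is the Dirac mass at time zero. Let $\nu_e=\mu_e/w_e$, let $\bar t_e$ be its mean, and put
$$d(e,g)=\iint|t-t'|\,\nu_e(dt)\nu_g(dt'),\qquad Q_j=\Big(\max_km_{jk}-\lambda\Big)_+.$$
These numbers are continuous in $\tau$, and $w_e,m_e$ are nondecreasing.

The components of the graph $\{m_e>\lambda\}$ are the **clusters**. A **circuit** is either a single pair or the edge set of a simple cycle. A solution of (1) is **good at $\tau$** if:

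- **(G1)** Every cluster has at most $L$ particles.
- **(G2)** Every circuit $\mathfrak c$ satisfies $\min_{e\in\mathfrak c}w_e\cdot\max_{e,g\in\mathfrak c}d(e,g)\le\lambda$.
- **(G3)** $\sum_jQ_j\le N^{1+\varepsilon}$.
- **(G4)** $\sum_j\min(Q_j\bar w_j(\gamma),1)\le N^\varepsilon$ for every $\gamma\in\Gamma$.

Call a chart **adapted** if $\Theta_{ij}:=\int\sigma_{ij}\,d\mu_{ij}\le\Lambda$ for all pairs of its labels.

**Lemma 5.** *Assume (G2). A chart is adapted if both of the following hold.*

1. *Every pair of its labels with $w_{ij}>6\lambda$ lies in one tree, and $w_e\ge w_{ij}/2$ on $P_{ij}$.*
2. *Every edge satisfies $|t_e-\bar t_e|\le\lambda\log^3N/w_e$.*

*Proof.* If $w_{ij}\le6\lambda$, use $\sigma_{ij}\le1$. Otherwise $\{ij\}\cup P_{ij}$ is a circuit, so
$$\Theta_{ij}\le w_{ij}\sum_{e\in P_{ij}}\big(d(ij,e)+|t_e-\bar t_e|\big)\le C\lambda\log^3N\le\Lambda.\qquad∎$$

We will use the following standard property of a maximum-weight spanning forest of a graph. If $ij$ is an edge of the graph, then every edge of $P_{ij}$ has weight at least that of $ij$.

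**Lemma 6.** *Suppose that the datum is typical and the solution is good at $\tau$. Put $\Delta_j=R+N^{-s/5}\sqrt{Q_j/N}$ and $\mathcal B=\{j:Q_j\ge\lambda\}$.*

*(a) On $[0,\tau]$, $|Z_j-\bar Z_j|\le C\Delta_j\le N^{-s/6}$ and $|X_{ij}|\ge N^{-2}$.*

*(b) If a tree of an adapted chart is a union of clusters, then its trajectories form a model.*

*(c) For every adapted chart on $\{1,\dots,N\}$, we have $\sigma_{ij}\le C\sqrt{N\Lambda}\,|X_{ij}|$, and for every $i$,*
$$\sum_jb_{ij}\le CT,\qquad \max_jb_{ij}+\sum_jb_{ij}^-\le N^{-s/5},\qquad \sum_{j\in\mathcal B}b_{ij}\le\frac{CN^\varepsilon}\lambda.$$

*Proof.* By Cauchy–Schwarz and (G3),
$$\frac1N\int_0^\tau|X_{ij}|^{-2}\le\sqrt{m_{ij}/N}\le N^\varepsilon,\qquad \frac1N\int_0^\tau|X_{ij}|^{-\alpha}\le N^{-s/5}\sqrt{m_{ij}/N}+N^{-3/5}.\tag{8}$$
The last expression is at most $C\Delta_i$. It is $o(\ell_1)$ when $m_{ij}\le\lambda$.

Let $S(i)$ be the cluster of $i$ at horizon $\tau$, and set
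$$\mathcal R_i(t)=\int_0^t\Big(\frac1N\sum_{j\notin S(i)}K(Z_{ij})-E(Z_i)\Big).$$
Let $t_1\le\tau$ be maximal such that all $Z_i\in B_{M+1}$ and all $|\mathcal R_i|\le R$ on $[0,t_1]$. We work on this interval and improve both bounds.

Gronwall's lemma, (G1) and (8) give $|Z_j-\bar Z_j|\le C\Delta_j$. This is at most $N^{-s/6}$ by (G3), which improves the first bound.

Speeds are bounded. So if $r=|X_e(t)|\le\ell$, then
$$\mu_e([t-cr,t])\ge\frac c{Nr^2};\tag{9}$$
the atom at zero covers the case $t<cr$. Together with (G3), this gives $|X_e|\ge N^{-2}$.

On each cluster, take a spanning tree of $\{m_e>\lambda\}$ of maximum $w$-weight, with times $\min(\bar t_e,t_1)$. Truncating the times at $t_1$ can only decrease $\sigma_{ij}$ on $[0,t_1]$. By Lemma 5 and (8), the cluster is therefore a model on $[0,t_1]$. Fix $i$, and choose $\gamma\in\Gamma$ within $CR$ of $Z_i$.

Call $j$ *exceptional* if $j\in S(i)$ or $\bar w_j(\gamma)(NR^2+Q_j)\ge N^{-\varepsilon}$, and *regular* otherwise. By (T2) and (G4),
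$$\#\{\text{exceptional }j\}\le CN^{6\varepsilon},\qquad \sum_{j\text{ regular}}(1+Q_j)\bar w_j\le2N^\varepsilon.\tag{10}$$
If $r=\min_tr_j+\ell\le T$, then $\bar w_j\ge c/(Nr^2)$. Thus regular particles satisfy $\Delta_j=o(\min_tr_j)$, uniformly in $j$. For them $|X_{ij}|$ is comparable to $r_j$. By (T2) and (10),
$$\frac1N\sum_{j\text{ regular}}\int_0^Tr_j^{-\alpha-1}dt\le CT+CN^{\varepsilon-s/4}.\tag{11}$$

Now compare $\mathcal R_i(t)$ with the expression in (T3).

- The exceptional terms in either sum total $O(N^{6\varepsilon}\ell_1)=o(R)$.
- The field terms differ by at most $CTR$.
- For regular $j$, neither the cutoff nor the projection in $\bar k_j$ is active, by (8). The two forces differ by at most $C\Delta_jr_j^{-\alpha-1}$. By (10) and (11), these differences contribute at most $(CT+o(1))R+CN^\varepsilon\ell$.

Hence $|\mathcal R_i|\le R/2$, and so $t_1=\tau$. This proves (a).

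Part (b) follows, because each pair from different clusters changes the residual by $o(\ell_1)$.

For (c), the first inequality is clear if $r=|X_{ij}(t)|>\ell$ or $\sigma_{ij}(t)\le2r$. Otherwise (9) gives $\sigma_{ij}(t)\le CN\Lambda r^2$, and we use $\sigma_{ij}^2\le\sigma_{ij}$.

By (6) and (10), exceptional particles contribute $O(N^{6\varepsilon-s/4}\Lambda)=o(N^{-s/5})$ to each of the three sums. By (10) and (11), regular particles contribute at most $CT$, $CN^{\varepsilon-s/4}$ and $CN^\varepsilon/\lambda$ respectively. The maximum is bounded by (6). ∎

## 5. The density bound

Fix a deterministic chart $\mathcal C$ on a set $I$ of $n$ labels, and let $\tau$ be its largest time. Let $\Omega_{\mathcal C}$ be the event that:

- the datum is typical and the solution is good at $\tau$;
- at this horizon, $\mathcal C$ is adapted and each of its trees is a union of clusters.

If $\tau=0$, let $\Omega_{\mathcal C}$ instead be the whole probability space.

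**Proposition 7.** *For fixed $n$ and large $N$, uniformly in $\mathcal C$, the coordinates $y_I$ satisfy*
$$\mathbb P(\Omega_{\mathcal C},\ y_I\in A)\le C_n|A|\qquad\text{for all Borel }A\subset\mathbb R^{6n}.$$

*Proof.* For $\tau=0$ this follows from Lemma 1. Assume $\tau>0$ and let $J$ be the set of remaining labels.

**Step 1: a random chart on $J$.** Given any collision-free curves indexed by $J$, draw independent variables $\zeta_e,\zeta'_e$ with density $\frac12e^{-|\zeta|}$, two for each pair. Put
$$\hat w_e=\max(w_e,3\lambda)\exp(N^{-\varepsilon}\zeta_e).$$
Take the spanning forest of $\{\hat w_e>5\lambda\}$ of maximum $\hat w$-weight, with roots and orientations chosen by a fixed rule. Let $t_e=t'_e$ be the point of $N^{-2}\mathbb Z\cap[0,\tau]$ nearest to
$$\hat t_e=\bar t_e+\lambda\zeta'_e/\hat w_e.$$
This defines a probability $\pi_Z$ on a finite set of timed forests $G$.

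Let $\pi_Z^\circ(G)$ be the probability of obtaining $G$ with all $|\zeta_e|,|\zeta'_e|\le\log^2N$. Then $\sum_G\pi_Z^\circ(G)\ge\frac12$.

Suppose $Z\in\Omega_{\mathcal C}$ and $\pi_Z^\circ(G)>0$. The edges of $G$ have $w_e>4\lambda$ and $\hat w_e=(1+o(1))w_e$. So its nontrivial trees lie in $\mathcal B$ and have at most $L$ vertices. By Lemma 5, $G$ is adapted; the rounding is harmless because $w_e\le2N^{1+\varepsilon}$. Pairs between $I$ and $J$ have $w_e\le\lambda$. Hence $\mathcal C\cup G$ is adapted.

**Step 2: change of variables.** Fix $G$. The map from initial data to the coordinates $(y_I,y_J)$ of $\mathcal C\cup G$ is injective on $\Omega_{\mathcal C}\cap\{\pi^\circ_Z(G)>0\}$. Indeed, let $\xi$ be the difference of two solutions with equal coordinates. Then (3), Lemma 1 and Lemma 6(c) give $\sum\|\xi\|_i\le CT\sum\|\xi\|_i$, so $\xi=0$.

The linearization of (1) is small, so the Jacobian $D_G(Z)$ is nonzero by Lemma 2. Therefore
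$$\mathbb P(\Omega_{\mathcal C},\,y_I\in A)\le2\int_Ady_I\sum_G\int dy_J\,\frac{\pi^\circ_Z(G)\prod_{i=1}^Nf_0(Z_i(0))}{D_G(Z)},\tag{12}$$
where we integrate only over attained coordinates.

Fix an attained value $y_I$. Choose one solution in $\Omega_{\mathcal C}$ with this value, and call its tagged trajectories $(\gamma_i)_{i\in I}$. By Lemmas 6(b) and 3(a), every solution in $\Omega_{\mathcal C}$ with the same $y_I$ satisfies $|Z_i-\gamma_i|\le CR$ for $i\in I$. Introduce the driven system
$$\ddot X'_j=\frac1N\sum_{k\in J\setminus\{j\}}K(Z'_{jk})+\frac1N\sum_{i\in I}K_R(Z'_j-\gamma_i),\qquad j\in J.\tag{13}$$
It depends on $y_I$, but not on $G$ or $y_J$.

**Step 3: a nearby solution of (13).** Take $Z,G$ occurring in (12) with this $y_I$. We construct a solution $X'=X+\xi$ of (13) with the same $G$-coordinates.

Put $\eta=N^{2\varepsilon}R/\lambda$. Then $\eta\le R$ and $\sqrt{N\Lambda}\,\eta\le N^{-5\varepsilon}$. Consider the closed convex set of $C^1$ families $\xi$ with zero $G$-coordinates such that
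$$\sum_{j\in J}\|\xi\|_j\le nR,\qquad \sum_{j\in(\mathcal B\cap J)\cup\{j_0\}}\|\xi\|_j\le\eta\quad\text{for every }j_0\in J.\tag{14}$$
By Lemmas 1 and 6(c), on this set
$$|\xi_{jk}|\le\omega_{jk}|X_{jk}|,\qquad \omega_{jk}:=C\sqrt{N\Lambda}\,(\|\xi\|_j+\|\xi\|_k)\le CN^{-5\varepsilon}.\tag{15}$$
In particular, all distances within $J$ are preserved up to a factor $1+o(1)$.

Map $\xi$ to the family $\tilde\xi$ with zero coordinates whose acceleration is the right side of (13) at $X+\xi$, minus $\ddot X_j$. For $i\in I$,
$$|K_R(Z'_j-\gamma_i)-K(Z_{ji})|\le CR|X_{ij}|^{-\alpha-1},\qquad |\nabla K_R(Z'_j-\gamma_i)|\le C|X_{ij}|^{-\alpha-1}.$$
To check these, treat separately the cases where $|X_{ij}|$ is below or above a large multiple of $R$. It follows that
$$\int_0^\tau|\ddot{\tilde\xi}_j|\le C\sum_{k\in J}b_{jk}(\|\xi\|_j+\|\xi\|_k)+CR\sum_{i\in I}b_{ij}.$$
Both index sets in (14) are unions of trees. By Lemmas 1 and 6(c), the two sums for $\tilde\xi$ are at most
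$$CTnR\qquad\text{and}\qquad CT\eta+CnN^\varepsilon R/\lambda.$$
So the map preserves (14). The same derivative bounds show that it is $CT$-Lipschitz for the norm $\sum_j\|\cdot\|_j$. Its fixed point gives the required solution $Z'$.

**Step 4: comparison of the factors in (12).**

*Initial density.* The initial state changes only for $j\in\mathcal B$. By (T1) and the Lipschitz bound on $\sqrt{f_0}$,
$$\sqrt{f_0(Z'_j(0))}\ge\sqrt{f_0(Z_j(0))}\,\big(1-CN^{(1+\varepsilon)/2}\|\xi\|_j\big).$$
By (14), $\prod_Jf_0(Z_j(0))\le2\prod_Jf_0(Z'_j(0))$.

*Jacobian.* Let $D'_G(Z')$ be the Jacobian of the $G$-coordinates for (13). Both linearized systems are small. In each, delete all terms involving a label in $I$. By Lemmas 2 and 6(c), this changes the logarithm of the determinant by at most $Cn$. The tagged block then describes free motion and has absolute determinant $1$.

It remains to compare the $J$–$J$ coefficients along $Z$ and $Z'$. By the second-derivative bounds on $K$, the integrand of $[A-A',B-B']_{jk}$ is at most that of $b_{jk}$ times $C(|\xi_{jk}|/|X_{jk}|+|\dot\xi_{jk}|)$. Splitting at distance $N^{-1/4}$ gives
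$$\sum_{j,k}[A-A',B-B']_{jk}\le CnR\big(\sqrt{N\Lambda}\,N^{-s/5}+N^{1/4}\big)=o(1).$$
Hence $0<D'_G(Z')\le C_nD_G(Z)$.

*Probability of the chart.* By (15), the densities of $\mu'_e$ and $\nu'_e$ with respect to $\mu_e$ and $\nu_e$ are $1+O(\omega_e)$. Thus $\log\max(w_e,3\lambda)$ changes by $O(\omega_e)$, and it does not change unless $w_e\ge2\lambda$. Also, by (G2),
$$|\bar t'_e-\bar t_e|\le C\omega_e\int|t-\bar t_e|\,d\nu_e\le C\omega_e\lambda/w_e.$$
Pairs with $w_e\ge2\lambda$ have both ends in $\mathcal B$, and each label belongs to at most $L$ of them. So $\sum_{w_e\ge2\lambda}\omega_e\le CN^{-5\varepsilon}$ by (14).

The forest $G$ is a function of all the $\log\hat w_e$ and of the $\hat t_e$ on the selected edges. Compare the joint densities of these variables for $Z$ and $Z'$, on the region that defines $\pi_Z^\circ$. Their ratio is at most
$$\exp\Big(CN^\varepsilon\sum_{w_e\ge2\lambda}\omega_e\Big)\le2.$$
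Hence $\pi^\circ_Z(G)\le2\pi_{Z'}(G)$.

**Step 5: normalization.** By Step 4, the integrand in (12) is at most
$$C_n\,\pi_{Z'}(G)\prod_{j\in J}f_0(Z_j'(0))\big/D'_G(Z').$$
Apply the area formula to the $G$-coordinates of (13), on the open set of data whose solution exists without collision on $[0,\tau]$. For our fixed $y_I$, the sum over $G$ of the inner integrals in (12) is then at most
$$C_n\int\sum_G\pi_{Z'}(G)\prod_{j\in J}f_0(Z'_j(0))\,dZ'(0)\le C_n.\qquad∎$$

The last step uses only total mass. It does not require the driven system to be good, so the argument is not circular.

## 6. Proof of the theorem

Take a typical datum. Let $\tau_*$ be the first horizon in $[0,T]$ at which one of the following happens:

- the graph $\{m_e\ge\lambda\}$ has a component with more than $L$ vertices;
- a left side in (G2)–(G4) is at least its right side.

Put $\tau_*=\infty$ if neither happens. By Lemma 6(a), the solution continues up to $\min(\tau_*,T)$. If $\tau_*>0$, continuity shows that it is good at every horizon up to and including that time.

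Let $\mathcal F$ be the event that the datum is typical and $\tau_*\le T$. On $\mathcal F$, evaluate all pair quantities at $\tau_*$. Conditions (G1), (G2) and the bound $|X_{ij}|\ge N^{-2}$ hold there even when $\tau_*=0$, by (T1).

### 6.1 Counting trees

Call a labelled tree *eligible* if:

- it has at most $2L$ vertices, and these form a union of clusters;
- it is a spanning tree of maximum $w$-weight for the graph $\{m_e\ge\lambda\}$ on those vertices.

Let $\mu_e^\circ$ be the restriction of $\mu_e$ to $\{|t-\bar t_e|\le2\lambda/w_e\}$. By (G2) and Markov's inequality, its mass $|\mu_e^\circ|$ is at least $w_e/2$.

Take disjoint eligible trees, times $t_e\in\operatorname{supp}\mu_e^\circ$, and any $t'_e\le\tau_*$. The resulting chart $\mathcal C$ is adapted by Lemma 5. Adaptedness, and being a union of clusters, persist when the horizon is reduced to the largest chart time. So the datum belongs to $\Omega_{\mathcal C}$.

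We use three kinds of edge factors:
$$\mathsf O_e=\int\mu_e^\circ(dt_e)\Big(1+\int_0^{\tau_*}|X_e(t'_e)|^{-1}dt'_e\Big),$$
$$\mathsf M^{ij}_e=\int\mu_e^\circ(dt_e)\Big(1+\int^*|X_{ij}(t'_e)|^{-1}dt'_e\Big),\qquad \mathsf C^{ij}_e=\int\mu_e^\circ(dt_e)\int^*|t'_e-t_e|^2\mu_{ij}(dt'_e).$$
The star restricts to those $t'_e\in[0,\tau_*]$ for which $e$ may be special for the path $P_{ij}$. This depends on the other times $t_g$, so in a product a starred factor is placed inside the other integrals. For the terms "$1$", take $e$ ordinary and $t'_e=t_e$.

Fix a labelled forest with a bounded number of vertices. Assign one factor to each edge, with at most one starred factor per tree. Consider the expectation of the product on the event that $\mathcal F$ holds and the trees are eligible.

By Fubini's theorem we may fix the times. Proposition 7 then replaces the coordinates by Lebesgue variables, which range over bounded sets. Use (4) and (7), integrating first in the $U_e$, then in the $Y_e$, and then in the times. We obtain the product of the following contributions:
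$$\mathsf O_e,\ \mathsf M_e^{ij}:\ \frac{C\log^2N}{N},\qquad\quad \mathsf C_e^{ij}:\ \frac{C\log^3N}{N^2}.\tag{16}$$
In $\mathsf C_e^{ij}$, the atom at $t_e=t'_e=0$ contributes nothing. An additional factor $\phi(Z_r(0))\ge0$ at a root contributes $\int_{\operatorname{supp}f_0}\phi$.

Now let $i,j$ lie in an eligible tree, with $m_{ij}\ge\lambda$. For $e\in P_{ij}$ and any edge $g$,
$$\frac{w_{ij}}{|\mu_e^\circ|}\le2,\qquad \frac1{|\mu_g^\circ|}\le\frac2\lambda\Big(1+\int_0^{\tau_*}|X_g|^{-1}dt\Big).$$
Let $\operatorname{Av}$ denote the average over independent times $t_g$ with laws $\mu_g^\circ/|\mu_g^\circ|$. For any choice of these times, the starred domains of the edges $e\in P_{ij}$ cover $[0,\tau_*]$. Also $\Theta_{ij}^2\le w_{ij}\int\sigma_{ij}^2\,d\mu_{ij}$. Averaging therefore gives
$$m_{ij}\le C\sum_{e\in P_{ij}}\Big(\prod_{g\ne e}\frac{\mathsf O_g}\lambda\Big)\mathsf M_e^{ij},\qquad \operatorname{Av}\Theta_{ij}^2\le C\sum_{e\in P_{ij}}\Big(\prod_{g\ne e}\frac{\mathsf O_g}\lambda\Big)\mathsf C_e^{ij}.\tag{17}$$
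Finally, there are at most $CN^n$ labelled trees with $n\le2L$ vertices.

### 6.2 The four ways to stop

**A large component.** Add adjacent clusters one at a time to obtain an eligible tree with $L<n\le2L$ vertices. Each of its edges has $\mathsf O_e\ge\lambda/2$. By (16), the probability is at most
$$CN(\log^2N/\lambda)^L\le N^{-1/2}.$$

**Equality in (G2).** Let $\mathfrak c$ be the circuit. Since $d\le\frac12$, all its pairs have $w\ge2\lambda$, so it lies in one cluster. Take an eligible tree on that cluster, with any times $t_e$.

If the tree paths of $h,h'\in\mathfrak c$ share an edge, then
$$d(h,h')\le\Theta_h/w_h+\Theta_{h'}/w_{h'}.$$
This includes the case $h=h'$.

If $\mathfrak c$ is a cycle, this overlap relation connects all its edges. Indeed, the tree paths sum to zero modulo $2$. If they split into two classes with no common edge, each class would sum to zero. A nonempty proper subset of the simple cycle would then have no boundary, which is impossible.

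The triangle inequality for $d$ now gives $\lambda\le2\sum_{h\in\mathfrak c}\Theta_h$. Square, average, and apply (16) and (17). The probability is at most
$$\frac C{\lambda^2}\sum_{n=2}^LN^n\,\frac{\log^3N}{N^2}\Big(\frac{\log^2N}{N\lambda}\Big)^{n-2}\le\frac{C\log^3N}{\lambda^2}.$$

**The bound in (G3) is reached.** If $Q_j>0$, then $Q_j\le m_{jk}$ for some $k$ with $m_{jk}>\lambda$. Apply (16) and (17) to an eligible tree on the cluster of $j$:
$$\mathbb E\Big[\mathbf 1_{\mathcal F}\sum_jQ_j\Big]\le C\sum_{n=2}^LN^n\,\frac{\log^2N}N\Big(\frac{\log^2N}{N\lambda}\Big)^{n-2}\le CN\log^2N.$$
The probability is therefore at most $CN^{-\varepsilon}\log^2N$.

**The bound in (G4) is reached.** Fix $\gamma\in\Gamma$ and an integer $p$. The weight $\bar w_j(\gamma)$ is a function of $Z_j(0)$. Since the characteristic flow is bi-Lipschitz, its integral over $\operatorname{supp}f_0$ is at most $CN^{-1}\log N$.

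Repeat the preceding computation for $p$ disjoint trees rooted at $j_1,\dots,j_p$. This gives
$$\mathbb E\Big[\mathbf 1_{\mathcal F}\sum_{\substack{j_1,\dots,j_p\\ \text{in distinct clusters}}}\ \prod_{a=1}^pQ_{j_a}\bar w_{j_a}(\gamma)\Big]\le C_p\log^{3p}N.$$
If $\sum_j\min(Q_j\bar w_j,1)\ge N^\varepsilon$, the sum inside the expectation is at least $(N^\varepsilon-pL)^p$. Choose $p$ so large that the resulting probability, summed over $\Gamma$, is at most $N^{-1}$. This choice does not affect $T$, which depends on the size of individual trees and not on their number.

### 6.3 Conclusion

By Lemma 4 and these four estimates, with probability at least $1-N^{-\varepsilon/2}$ the datum is typical and $\tau_*=\infty$. The solution is then good at $T$. Lemma 6(a) gives the absence of collisions and the uniform estimate. Together with (G3), it also gives
$$\frac1N\sum_j\sup_{[0,T]}|Z_j-\bar Z_j|^2\le CR^2+\frac C{N^2}\sum_jQ_j\le N^{-1+5\varepsilon}.\qquad∎$$
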